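\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Hr}{\mathcal{H}_r}
\newcommand{\Dr}{\mathcal{D}^r_\alpha}
\begin{document}

\begin{center}
{\LARGE On the optimal arithmetic conditions for the linearization of finitely smooth circle diffeomorphisms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ be a circle diffeomorphism of class $C^r$, $r>2$, with irrational rotation number $\alpha$. For each real $s\geq1$ we determine exactly the set of $\alpha$ for which every such $f$ is $C^s$-conjugate to a rotation, and we do the same for absolutely continuous conjugacy. In particular, if $\alpha$ is Diophantine with exponent $\tau$ and $r-\tau>1$ is not an integer, then the conjugacy is of class $C^{r-\tau}$. This removes the loss of $\varepsilon$ from the theorem of Herman, Yoccoz, Katznelson and Ornstein. For $C^1$ and absolutely continuous conjugacy the answer involves a nonlinear condition, which is an analogue in finite smoothness of Yoccoz's condition $\mathcal H$. The proofs combine martingale estimates with a polynomial approximation of the renormalizations.
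\end{abstract}

\sloppy

\section{Introduction}

Circle diffeomorphisms are the basic example of a small divisor problem with a global theory. By Denjoy's theorem, an orientation-preserving $C^2$ diffeomorphism $f$ of $\T=\mathbb R/\Z$ with irrational rotation number $\alpha$ satisfies $f\circ H=H\circ R_\alpha$, where $R_\alpha(x)=x+\alpha$ and $H$ is a homeomorphism. The regularity of $H$ depends on that of $f$ and on the arithmetic of $\alpha$. Arnold \cite{Ar1961} treated analytic maps close to a rotation, and Herman \cite{He1979} proved the first theorem without a closeness assumption. In two classes the optimal arithmetic condition is known. All $C^\infty$ diffeomorphisms with rotation number $\alpha$ are $C^\infty$-linearizable if and only if $\alpha$ is Diophantine \cite{He1979,Yo1984}. In the analytic class the answer is Yoccoz's condition $\mathcal H$ \cite{Yo2002}.

In finite smoothness the picture has been less complete. Call $\alpha$ \emph{Diophantine with exponent} $\tau\ge1$ if $|q\alpha-p|\geq cq^{-\tau}$ for all integers $p$ and $q\ge1$, with some $c>0$. Extending \cite{Yo1984}, Katznelson and Ornstein \cite{KO1} proved that for such $\alpha$ and $f\in C^r$, $r>\tau+1$, one has $H\in C^{r-\tau-\varepsilon}$ for every $\varepsilon>0$. It was known that the exponent $r-\tau$ cannot be exceeded in general. Whether it is attained is a more delicate question. Sinai and Khanin \cite{KS1989} and Khanin and Teplinsky \cite{KT2009} showed that it is when $r\leq3$ and $r-\tau<2$. Teplinsky \cite{Te2008} extended this to $3<r<\tau+2<4$, and for $\tau=1$ statements without $\varepsilon$ go back to Herman \cite{He1983}. As far as we know, the general case has remained open; see \cite{GKK} for a recent account of the theory. On the critical line $r=\tau+1$, the known result concerns $r=2$. The conjugacy is then absolutely continuous if $\alpha$ is of bounded type \cite{KO2}, and it may be singular for every other $\alpha$ \cite{HS1982}. Conditions for $C^1$ conjugacy at $r=2$ are studied in \cite{LW}.

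In this paper we find necessary and sufficient arithmetic conditions for every $r>2$, for conjugacies of class $C^s$ with any $s\geq1$, and for absolutely continuous conjugacies. The exponent $r-\tau>1$ is attained whenever it is not an integer. On the critical line a nonlinear effect appears: the distortion created at one scale amplifies the small divisors at all later scales. Because of it, the theorem of \cite{KO2} has no direct analogue for $r>2$.

Our starting point is the work of Begmatov, Cunha and Dzhalilov \cite{BCD} on circle maps with breaks, which builds on the martingale method of \cite{KO2}. They expand the nonlinearity of $f$ in martingale differences $h_m$. The distance from the $n$-th renormalization to a M\"obius map is then controlled by $\sum_{m\geq n}\lambda^{m-n}\|h_m\|$, which is square summable in $n$. We apply this idea to the top derivative of $f$, and we replace M\"obius maps by polynomials of high degree. The size of the error is governed by a moment of a second martingale, the density of length with respect to the invariant measure. This gives a closed recursive inequality for that moment. We also use the a priori estimates and an interpolation argument of Yoccoz \cite{Yo1984}. The examples showing necessity come from a weighted form of the Anosov--Katok construction \cite{AK}.

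\section{Continued fractions and the condition $\Hr$}

Throughout, $r>2$ is real, $\alpha\in(0,1)$ is irrational, and
$$
k=\lceil r\rceil-1\geq2,\qquad \nu=\min\{1,r-2\}.
$$
Circle maps preserve orientation and are identified with their lifts. For $t\notin\Z$, the class $C^t$ consists of the functions whose derivative of order $\lfloor t\rfloor$ is H\"older with exponent $t-\lfloor t\rfloor$. We write $\|\cdot\|_t$ for the $C^t$ norm and $[\,\cdot\,]_t$ for its top order seminorm.

Let $p_n/q_n$ be the convergents of $\alpha$ and put $\delta_n=|q_n\alpha-p_n|$. The signs of $q_n\alpha-p_n$ alternate, and
\begin{equation}\label{cf}
q_{n+2}\geq2q_n,\quad \delta_n\geq2\delta_{n+2},\quad \frac1{2q_{n+1}}<\delta_n<\frac1{q_{n+1}},\quad q_n\delta_{n-1}+q_{n-1}\delta_n=1.
\end{equation}
The number $\alpha$ is Diophantine with exponent $\tau$ if and only if $q_{n+1}=O(q_n^\tau)$. For $s\geq1$ set
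$$
\gamma_n(s)=\frac{q_{n+1}}{q_n^{\,r-s}},\qquad \gamma_n=\gamma_n(1).
$$

\begin{lemm}\label{gaps}
Let $n\ge2$, and let $(t_i)_{i\in\Z}$ be nondecreasing with $t_{i+q_n}=t_i+1$. The points $y_i=y+i\alpha-t_i(q_n\alpha-p_n)$, $0\leq i<q_n$, cut $\T$ into arcs of lengths
$$
\delta_{n-1}+(t_{i+q_{n-1}}-t_i)\delta_n\in[\delta_{n-1},\delta_{n-1}+\delta_n].
$$
\end{lemm}
\begin{proof}
Modulo $1$, the sequence $y_i$ has period $q_n$, and $y_{i+q_{n-1}}-y_i$ is the stated length with a sign independent of $i$. The map $i\mapsto i+q_{n-1}$ is a cyclic permutation modulo $q_n$, and the lengths add up to $1$ by (\ref{cf}).
\end{proof}

\begin{defi}
A sequence $(\omega_n)_{n\geq n_0}$ of positive numbers is a \textbf{chain} if
$$
\omega_{n+1}=\begin{cases}
\max\Big\{\dfrac{q_n}{q_{n+1}}\,\omega_n,\ \omega_n^{r-1}\Big\}, & r\in\Z,\\[3mm]
\Big(\dfrac{q_n^2}{q_{n+1}^2}\,\omega_n^2+\omega_n^{2(r-1)}\Big)^{1/2}, & r\notin\Z.
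\end{cases}
$$
We write $\alpha\in\Hr$ if every chain which tends to zero satisfies $\omega_n=O(1/q_n)$.
\end{defi}

One should think of $\omega_n$ as the typical length of an interval of the $n$-th dynamical partition. In the variable $\zeta_n=(q_n\omega_n)^{r-2}$ the recursion reads
\begin{equation}\label{rec}
\zeta_{n+1}=\zeta_n\langle\gamma_n\zeta_n\rangle^{r-2},\qquad
\langle t\rangle=\begin{cases}\max\{1,t\},&r\in\Z,\\ \sqrt{1+t^2},&r\notin\Z,\end{cases}
\end{equation}
and $\gamma_n\zeta_n=\omega_n^{r-2}q_{n+1}/q_n$.

\begin{lemm}\label{chains}
{\rm(a)} There is $\omega_*=\omega_*(r)>0$ such that a chain having a term below $\omega_*$ tends to zero exponentially fast.

{\rm(b)} If $\alpha$ is Diophantine with an exponent $\tau<r-1$, then $\alpha\in\Hr$.
\end{lemm}
\begin{proof}
In both cases of the definition, $\omega_{n+1}\leq\omega_n(q_n/q_{n+1}+\omega_n^{r-2})$. If $(2\omega_n)^{r-2}\leq1/10$, this gives $\omega_{n+1}\leq2\omega_n$ and $\omega_{n+2}\leq\frac34\omega_n$. Assertion (a) follows.

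For (b), take $0<\epsilon<r-2$ with $q_{n+1}\leq q_n^{r-1-\epsilon}$ for large $n$. Let $\omega_n\to0$ be a chain. For $0<\theta\leq1$ and large $n$, the numbers $W_n=q_n^\theta\omega_n$ satisfy
\begin{equation}\label{W}
\frac{W_{n+1}}{W_n}\leq1+\omega_n^{r-2}q_n^{\theta(r-2-\epsilon)}=1+\omega_n^\epsilon W_n^{r-2-\epsilon}.
\end{equation}
By (a) there is a large $n_1$ with $\omega_{n_1}\prod_{n\geq n_1}(1+\omega_n^\epsilon)\leq1/2$. If $q_{n_1}^\theta\leq2$, induction gives $W_n\leq1$ for $n\geq n_1$. So $\omega_n=O(q_n^{-\theta'})$ for some $\theta'>0$. Given such a bound, (\ref{W}) shows that $\omega_n=O(q_n^{-\theta})$ for each $\theta\leq1$ with $\theta(r-2-\epsilon)<\theta'(r-2)$. After finitely many repetitions we reach $\theta=1$.
\end{proof}

\section{Main Results}

Let $\Dr$ be the set of $C^r$ circle diffeomorphisms with rotation number $\alpha$. For $f\in\Dr$, the homeomorphism $H$ with $f\circ H=H\circ R_\alpha$ is unique up to composition with a rotation. We call $f$ \textbf{$C^s$-linearizable} if $H$ is a $C^s$ diffeomorphism. Put
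$$
p(r,s)=\begin{cases}\infty,& s\notin\Z,\\ 1,& s\in\Z,\ r\notin\Z,\\ 2,& s\in\Z,\ r\in\Z.\end{cases}
$$

\begin{theo}\label{main1}
Let $r>2$ and $s>1$. Every $f\in\Dr$ is $C^s$-linearizable if and only if the sequence $q_{n+1}/q_n^{r-s}$ belongs to $\ell^{p(r,s)}$.
\end{theo}

\begin{cor}
Let $\alpha$ be Diophantine with exponent $\tau$, and suppose that $r-\tau>1$ is not an integer. Then every $f\in\Dr$ is $C^{r-\tau}$-linearizable.
\end{cor}

The second theorem treats the bottom of the scale.

\begin{theo}\label{main2}
Let $r>2$.

{\rm(a)} If $\alpha\in\Hr$, then for every $f\in\Dr$ both $H$ and $H^{-1}$ are absolutely continuous, and $DH\in L^{r-1}$. If $\alpha\notin\Hr$, there is $f\in\Dr$ with $DH=0$ almost everywhere.

{\rm(b)} Every $f\in\Dr$ is $C^1$-linearizable if and only if $\alpha\in\Hr$ and the sequence $q_{n+1}/q_n^{r-1}$ belongs to $\ell^{p(r,1)}$.
\end{theo}

\begin{rem}
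The condition $\Hr$ forces $\gamma_n\to0$. Indeed, if $\gamma_n\geq c>0$ infinitely often, then the solution of (\ref{rec}) with $\zeta_{n_0}=2/c$ is unbounded, and its chain tends to zero when $n_0$ is large. So boundedness of $\gamma_n$, which gives absolute continuity for $r=2$ by \cite{KO2}, does not suffice for any $r>2$.
\end{rem}

\begin{rem}
Summability of $\gamma_n$ does not imply $\Hr$. Since $\omega_{n+1}\geq\omega_n^{r-1}$, the chains starting from $\omega_*/2$ at late times show that $\Hr$ implies $\log q_n=o((r-1)^n)$. This fails if $q_{n+1}\asymp2^{-n}q_n^{r-1}$ and $q_1$ is large.
\end{rem}

\begin{rem}
Theorem \ref{main2} gives $C^1$-linearizability for some numbers which are not Diophantine with any exponent $\tau<r-1$. Let $q_{n+1}=q_n+q_{n-1}$ except along a sequence $n_i$, where $\gamma_{n_i}\asymp1/\log q_{n_i}$ and $\log q_{n_{i+1}}\geq2^iq_{n_i+1}^{r-2}$. For a chain tending to zero, $\gamma_n\zeta_n\leq2\omega_n^{r-2}$ off this sequence. Hence $\zeta_{n_{i+1}}=O(q_{n_i+1}^{r-2})$ and $\sum\gamma_n\zeta_n<\infty$. Thus $\alpha\in\Hr$ and $(\gamma_n)\in\ell^1$.
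\end{rem}

The rest of the paper is organized in the following way. Section 4 contains the a priori bounds and introduces the two martingales. In Section 5 we approximate the return maps by polynomials, and in Section 6 we deduce estimates for the conjugacy. Section 7 describes the construction of examples. The theorems are proved in Section 8.

\section{Dynamical partitions and two martingales}

In Sections 4--6 we fix $f\in\Dr$, with invariant probability measure $\mu=H_*(dx)$. The index $n$ is assumed to be large. The constants $C$, $c>0$ and $\lambda\in(0,1)$ do not depend on $n$ or on points of the circle, and $a\asymp b$ means $cb\leq a\leq Cb$.

Put $g_n=f^{q_n}-p_n$. Let $I_n(x)$ be the interval with endpoints $x$ and $g_n(x)$, and let $\hat I_n(x)$ be the interval with endpoints $g_n^{\pm1}(x)$. Then $I_{n}(x)\subset\hat I_{n-1}(x)$. Set
$$
m_n(x)=|I_n(x)|,\qquad M_n=\max m_n,\qquad u_n=m_n/\delta_n .
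$$
We have $\mu(I_n(x))=\delta_n$ and $\int u_n\,d\mu=1$. We use the following classical facts of Denjoy theory, valid for all $C^2$ diffeomorphisms (see \cite{He1979,Yo1984,KT2009}).

\begin{itemize}
\item[(D1)] The arcs $I_{n-1}(f^ix)$ with $0\leq i<q_n$ have disjoint interiors. Those with $0\leq i<2q_n$ cover $\T$.
\item[(D2)] $Dg_n\asymp1$. For $y\in\hat I_{n-1}(x)$ and $0\leq j\leq4q_n$ one has $m_{n-1}(y)\asymp m_{n-1}(x)$ and $Df^j(y)\,m_{n-1}(x)\asymp m_{n-1}(f^jx)$.
\item[(D3)] $m_{n+j}(x)\leq C\lambda^jm_n(x)$ for all $n,j\geq0$.
\end{itemize}

Write $NF=D\log DF$. For $r\geq3$ the next lemma is due to Yoccoz \cite{Yo1984}. We follow his argument, with a finite difference in place of the Schwarzian derivative.

\begin{lemm}\label{apriori}
For $0\leq j\leq2q_n$ we have $|Nf^j|\,m_{n-1}\leq CM_{n-1}^{\nu/2}$. Moreover, $\|\log Dg_n\|_0\leq CM_{n-1}^{\nu/2}$.
\end{lemm}
\begin{proof}
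Write $m=m_{n-1}$ and $M=M_{n-1}$. The expression
$$
Q_F(x,y)=\frac{DF(x)}{F(y)-F(x)}-\frac1{y-x}+\frac12NF(x)
$$
satisfies $Q_{F\circ G}(x,y)=Q_F(Gx,Gy)DG(x)+Q_G(x,y)$. Taylor's formula gives $|Q_f(x,y)|\leq C|y-x|^\nu$.

Let $F=f^j$ with $j\leq4q_n$, and let $x$ be a maximum point of $|NF|$. Choose $y=g_{n-1}^{\pm1}(x)$ so that $a=\frac12NF(x)(y-x)\geq0$. By (D1) and (D2),
$$
|(y-x)Q_F(x,y)|\leq C\sum_{i<4q_n}m(f^ix)^{1+\nu}\leq CM^\nu .
$$
By the choice of $x$, the mean of $DF/DF(x)$ between $x$ and $y$ is at most $(e^{2a}-1)/(2a)$. Therefore
$$
(y-x)Q_F(x,y)\geq\frac{2a}{e^{2a}-1}-1+a=a\coth a-1\geq c\min\{a,a^2\}.
$$
Hence $a\leq CM^{\nu/2}$, and so $\|Nf^j\|_0\leq CM^{\nu/2}/\min m$ for $j\leq4q_n$.

Let $m$ attain its minimum at $x_*$. Any point of $\T$ is $x=f^iy$ with $y\in I_{n-1}(x_*)$ and $i<2q_n$. The identity $Nf^j(x)Df^i(y)=Nf^{i+j}(y)-Nf^i(y)$ and (D2) give the first assertion.

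The function $\log Dg_n$ vanishes at some point $x'$, so it is $O(M^{\nu/2})$ on $I_{n-1}(x')$. For $i<2q_n$,
$$
\log Dg_n(f^iy)-\log Dg_n(y)=\log Df^i(g_ny)-\log Df^i(y)=O(M^{\nu/2}).
$$
The second assertion now follows from (D1).
\end{proof}

Put $\eta_n=M_{n-2}^{\nu/2}$. By (D3), $\sum\eta_n<\infty$ and $\eta_{n+1}\leq C\eta_n$. Lemma \ref{apriori} gives
\begin{equation}\label{slow}
\|Dm_{n-1}\|_0=\|Dg_{n-1}-1\|_0\leq C\eta_n,\qquad
\operatorname*{osc}_{\hat I_{n-1}(x)}\log Df^j\leq C\eta_n\quad(0\le j\leq2q_n).
\end{equation}

\textbf{The density martingale.} Let $\xi_n$ be the partition of $\T$ by the points $f^i(0)$, $0\leq i<q_n$. These partitions are nested. By Lemma \ref{gaps} with $t_i=\lfloor i/q_n\rfloor$, an atom has $\mu$-measure $\delta_{n-1}$ or $\delta_{n-1}+\delta_n$. It is therefore of the form $I_{n-1}(y)$ or $I_{n-1}(y)\cup I_n(y)$. Define
$$
U_n=\frac{|\Delta|}{\mu(\Delta)}\ \text{ on each }\Delta\in\xi_n,\qquad
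Z_n=\int U_n^{r-1}d\mu=\int U_n^{r-2}dx .
$$
The sequence $U_n$ is a martingale with respect to $\mu$. In particular $1\leq Z_n\leq Z_{n+1}$.

\medskip
\textbf{The martingale of the top derivative.} Suppose that $r\in\Z$, so that $D^kf\in C^1(\T)$. By a \emph{dyadic arc} we mean an arc of the standard dyadic grid of $\T$ or of its translate by $1/3$. The endpoints of generation $m$ of the two grids are at least $2^{-m}/3$ apart. So every short arc lies in a dyadic arc at most six times as long. For a dyadic arc $J$, let $\Lambda_J$ be the affine function which agrees with $D^kf$ at the ends of $J$, and put
$$
\beta(J)=|J|^{-1}\sup_J|D^kf-\Lambda_J|\leq C .
$$
The next estimate is a form of the square function bound of Dorronsoro \cite{Do1985} and Jones \cite{Jo1990}. We prove it by the martingale expansion used in \cite{BCD}.

\begin{lemm}\label{carleson}
Let $r\in\Z$. For every measurable function $W\geq0$ on $\T$,
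$$
\sum_{J\ \mathrm{dyadic}}\beta(J)^2\,|J|\,\inf_JW\leq C\int W\,dx .
$$
\end{lemm}
\begin{proof}
Consider one of the two grids. Let $h_l$ be the difference of the conditional expectations of $D^rf$, for the measure $dx$, on generations $l$ and $l-1$. If $J=[a,b)$ has generation $m$ and $y\in J$, then
$$
D^kf(y)-\Lambda_J(y)=\sum_{l>m}\int_a^yh_l\,dx .
$$
Since $h_l$ has zero mean on each arc of generation $l-1$, the $l$-th integral is at most $2^{-(l-1)/2}\|h_l\|_{L^2(J)}$ in absolute value. The Cauchy--Schwarz inequality gives
$$
\beta(J)^2|J|\leq C\sum_{l>m}2^{(m-l)/2}\|h_l\|^2_{L^2(J)} .
$$
Sum this over the arcs $J$ of the grid contained in a given one $J_0$. By orthogonality of the $h_l$,
$$
\sum_{J\subset J_0}\beta(J)^2|J|\leq C\|D^rf\|^2_{L^2(J_0)}\leq C|J_0| .
$$
Apply this bound to the maximal arcs $J_0$ with $\inf_{J_0}W>t$, and integrate over $t>0$.
\end{proof}

\section{Approximation of the return maps by polynomials}

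Fix an integer $K\geq2r/\nu$ and a number $L\geq K+1$. From now on constants may depend on $L$. Let $L'$ be a large constant, to be chosen in the next proof.

If $r\in\Z$, choose, measurably in $y$, a dyadic arc $J_n(y)$ of length at most $12L'm_{n-1}(y)$ which contains the $L'm_{n-1}(y)$-neighbourhood of $y$. Put $\beta_n(y)=\beta(J_n(y))$. If $r\notin\Z$, put $\beta_n\equiv1$. In both cases define
\begin{equation}\label{En}
E_n=\int m_{n-1}^{r-2}\,\beta_n\,dx+M_{n-1}^r,\qquad A_n=\frac{q_{n+1}}{q_n}E_n .
\end{equation}
Note that $E_n\leq CM_{n-1}^{r-2}\leq C\eta_n$. The $n$-th renormalization at a point $x$ is described by the rescaled displacement
$$
\rho(z)=\frac{m_n\big(x+z\,m_{n-1}(x)\big)}{m_{n-1}(x)} .
$$

\begin{prop}\label{poly}
For every $x$ there is a real polynomial $P$ of degree at most $K$ such that
$$
\|\rho-P\|_{C^k[-L,L]}\leq CE_n,
$$
and all coefficients of $P-\rho(0)$ are $O(\eta_n\rho(0)+E_n)$.
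\end{prop}
\begin{proof}
Write $m=m_{n-1}$, $M=M_{n-1}$, $x_i=f^i(x)$ and $d_i=Df^i(x)m(x)$. Then $d_i\asymp m(x_i)$ for $i\le q_n$, and $\sum_{i<q_n}d_i\leq C$. Put
$$
\varphi_i(z)=\frac{f(x_i+d_iz)-x_{i+1}}{d_{i+1}},\qquad F_j=\varphi_{j-1}\circ\dots\circ\varphi_0 .
$$
Thus $\varphi_i(0)=0$ and $D^l\varphi_i(z)=d_i^{\,l-1}D^lf(x_i+d_iz)/Df(x_i)$ for $1\le l\le r$. Also
\begin{equation}\label{rhoF}
\rho(z)=\rho(0)\pm\big(Dg_n(x)F_{q_n}(z)-z\big).
\end{equation}

\emph{Step 1: a single iterate.} Let $\pi_i$ be the polynomial of degree at most $k+1$ which has the same $k$-jet at $0$ as $\varphi_i$ and satisfies $D^{k+1}\pi_i=d_i^{\,k}\kappa_i/Df(x_i)$. The number $\kappa_i$ is chosen as follows. If $r\notin\Z$, take $\kappa_i=0$. If $r\in\Z$, take the slope of $\Lambda_{J_n(y)}$, where $y$ minimizes $\beta_n$ on $I_{n-1}(x_i)$. In both cases $|\kappa_i|\leq C$. By (D2) we can fix $L'$ so large that this arc $J_n(y)$ contains the $3Ld_i$-neighbourhood of $x_i$. Then
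\begin{align*}
e_i:=\|\varphi_i-\pi_i\|_{C^k[-3L,3L]}
&\leq Cd_i^{\,k-1}\sup_{|t|\leq3Ld_i}|D^kf(x_i+t)-D^kf(x_i)-\kappa_it|\\
&\leq Cd_i^{\,r-1}\min_{I_{n-1}(x_i)}\beta_n .
\end{align*}
By (D1) and (D2), $\sum_{i<q_n}e_i\leq CE_n$.

\emph{Step 2: composition of the polynomials.} Put $P_j=\pi_{j-1}\circ\dots\circ\pi_0$ and $R=c_0M^{-\nu/2}$. We claim that, for a small constant $c_0$,
\begin{equation}\label{wide}
|P_j(z)|\leq2|z|\qquad\text{for }z\in\mathbb C,\ |z|\leq R,\ 0\le j\leq q_n .
\end{equation}
The coefficient of $z^l$ in $\pi_i$ is $O(d_i^{\,l-1})$. It equals $1$ for $l=1$, and $b_i=\frac12Nf(x_i)d_i$ for $l=2$. So for $0<d_i|z|\leq c$,
$$
\frac1{\pi_i(z)}=\frac1z-b_i+O(d_i^2|z|).
$$
By Lemma \ref{apriori}, $\sum_{i<j}b_i=\frac12Nf^j(x)m(x)=O(M^{\nu/2})$. Suppose that (\ref{wide}) holds for all indices below $j$. Since $\sum d_i^2\leq CM$ and $\nu\leq1$, for $0<|z|\le R$ and small $c_0$ we get
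$$
\Big|\frac1{P_j(z)}-\frac1z\Big|\leq CM^{\nu/2}+CMR\leq\frac1{2R}.
$$
This proves (\ref{wide}) for $j$.

By Cauchy's estimates, the coefficient of $z^l$ in $P_j$ is at most $2R^{1-l}$ in absolute value. Hence the $P_j$ are bounded in $C^k[-L,L]$. Moreover, truncating $P_{q_n}$ at degree $K$ changes it in this norm by $O(R^{-K})=O(M^r)$.

\emph{Step 3: comparison.} Let $D_j=\|F_j-P_j\|_{C^k[-L,L]}$. As long as $D_j\leq1$, the maps $F_j$ and $P_j$ send $[-L,L]$ into $[-3L,3L]$ and are bounded in $C^k$. We have
$$
F_{j+1}-P_{j+1}=(\varphi_j-\pi_j)\circ F_j+(F_j-P_j)+\big((\pi_j-\id)\circ F_j-(\pi_j-\id)\circ P_j\big)
$$
and $\|\pi_j-\id\|_{C^{k+1}[-3L,3L]}\leq Cd_j$. Therefore $D_{j+1}\leq(1+Cd_j)D_j+Ce_j$. Since $E_n\to0$, induction gives $D_j\leq CE_n$ for all $j\leq q_n$. In (\ref{rhoF}), replace $F_{q_n}$ by the truncation of $P_{q_n}$. The resulting polynomial $P$ satisfies the first assertion.

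\emph{Step 4: almost periodicity.} The map $g_{n-1}$ sends $I_n(y)$ onto $I_n(g_{n-1}y)$. Let $z_j=(g_{n-1}^j(x)-x)/m(x)$ for $0\leq j\leq K$. By (\ref{slow}),
$$
z_j=\pm j+O(\eta_n),\qquad \rho(z_j)=\rho(0)(1+O(\eta_n)).
$$
So $P-\rho(0)$ is $O(\eta_n\rho(0)+E_n)$ at $K+1$ well separated points of $[-L,L]$. Lagrange's interpolation formula gives the second assertion.
\end{proof}

\section{Estimates for the conjugacy}

\begin{lemm}\label{ratio}
Uniformly on $\T$,
$$
\frac{u_n}{u_{n-1}}=1+O(\eta_n+A_n),\qquad \frac{U_n}{u_{n-1}}=1+O(\eta_n),\qquad \frac{U_{n+1}}{U_n}=1+O(\eta_n+A_n).
$$
\end{lemm}
\begin{proof}
Put $w=u_n/u_{n-1}$. Since $u_n$ and $u_{n-1}$ have the same $\mu$-integral, $w(x)=1$ for some $x$. At this point $\rho(0)=\delta_n/\delta_{n-1}\asymp q_n/q_{n+1}$. By Proposition \ref{poly} and (\ref{slow}), $w=1+O(\eta_n+A_n)$ on $I_{n-1}(x)$. The quotient $w(f^iy)/w(y)$ is the ratio of the means of $Df^i$ over $I_n(y)$ and $I_{n-1}(y)$. For $i<2q_n$ it is $1+O(\eta_n)$ by (\ref{slow}). Now (D1) gives the first estimate.

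On an atom $I_{n-1}(y)$ we have $U_n=u_{n-1}(y)$. On an atom $I_{n-1}(y)\cup I_n(y)$,
$$
U_n=u_{n-1}(y)\Big(1+\frac{\delta_n}{\delta_{n-1}+\delta_n}(w(y)-1)\Big)=u_{n-1}(y)\big(1+O(\eta_n+E_n)\big).
$$
By (\ref{slow}), $u_{n-1}$ varies on an atom by a factor $1+O(\eta_n)$. This gives the second estimate. The third follows from the first two.
\end{proof}

Define $c_n$ by $E_n=c_nZ_nq_n^{2-r}$, that is,
\begin{equation}\label{An}
A_n=c_n\gamma_nZ_n .
\end{equation}

\begin{prop}\label{moment}
We have $Z_n=o(q_n^{r-2})$, $c_n\leq C$ and
\begin{equation}\label{Zrec}
Z_{n+1}\leq(1+C\eta_n)\,Z_n\,(1+CA_n^2)^{(r-2)/2}.
\end{equation}
If $r\in\Z$, then for every $N$
\begin{equation}\label{ltwo}
\sum_{n\leq N}c_n^2Z_n\leq CZ_N .
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{ratio}, $U_n\asymp q_nm_{n-1}$. Hence $Z_nq_n^{2-r}\asymp\int m_{n-1}^{r-2}dx$. This integral tends to zero, and by (D2) it is at least $cM_{n-1}^{r-1}$. So (\ref{En}) gives
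\begin{equation}\label{cn}
c_nZ_n\leq C\int U_n^{r-2}\beta_n\,dx+CM_{n-1}Z_n ,
\end{equation}
and in particular $c_n\leq C$.

If a random variable $X\geq0$ has mean $1$ and $|X-1|\leq a$, then
$$
\mathbb EX^{r-1}\leq(1+Ca^2)^{(r-2)/2}.
$$
For $a\leq1/2$ this follows from Taylor's formula, because the linear term has zero mean. For $a\geq1/2$ it follows from $X^{r-1}\leq(3a)^{r-2}X$. Apply it on each atom of $\xi_n$ to $X=U_{n+1}/U_n$, with $a=C(\eta_n+A_n)$. This gives (\ref{Zrec}).

Now let $r\in\Z$. By (\ref{cn}) and the Cauchy--Schwarz inequality,
$$
c_n^2Z_n\leq C\int U_n^{r-2}\beta_n^2\,dx+CM_{n-1}^2Z_n .
$$
The sum of the last terms over $n\leq N$ is at most $CZ_N$. Put $U^*=\max_{n\leq N}U_n$. If $J=J_n(y)$ and $n\le N$, then $U_n(y)\leq C\inf_JU_n\leq C\inf_JU^*$ by (\ref{slow}). By (D3), for given $y$ and $J$ the equality $J_n(y)=J$ holds for boundedly many $n$. Therefore Lemma \ref{carleson} gives
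$$
\sum_{n\leq N}\int U_n^{r-2}\beta_n^2\,dx\leq C\sum_J\beta(J)^2|J|\inf_J(U^*)^{r-2}\leq C\int(U^*)^{r-2}dx .
$$
Since $U^*$ is $\xi_N$-measurable, the last integral equals $\int(U^*)^{r-2}U_N\,d\mu\leq\int(U^*)^{r-1}d\mu$. By Doob's maximal inequality this is at most $CZ_N$.
\end{proof}

\begin{prop}\label{bounded}
If $\alpha\in\Hr$, then the sequence $Z_n$ is bounded. If moreover $r\in\Z$, then $(c_n)\in\ell^2$.
\end{prop}
\begin{proof}
Given a constant $B$, consider the solution of (\ref{rec}) with $\zeta_{n_0}=BZ_{n_0}$. Since $Z_n=o(q_n^{r-2})$, Lemma \ref{chains}(a) shows that its chain tends to zero when $n_0$ is large. Then $\zeta_n$ is bounded, because $\alpha\in\Hr$. We compare $Z_n$ with such a solution, for a constant $B$ independent of $n_0$. Put $\Pi_n=\prod_{j\geq n}(1+C\eta_j)$, with $C$ from (\ref{Zrec}), and assume that $\Pi_{n_0}\leq3/2$.

Let $r\notin\Z$. By (\ref{An}) and (\ref{Zrec}), for large $B$ the numbers $\tilde Z_n=\frac23B\,\Pi_nZ_n$ satisfy $\tilde Z_{n+1}\leq\tilde Z_n\langle\gamma_n\tilde Z_n\rangle^{r-2}$. Hence $\tilde Z_n\leq\zeta_n$ for $n\geq n_0$, and $Z_n$ is bounded.

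Let $r\in\Z$, and suppose that $Z_n\to\infty$. Define $n_{i+1}$ as the first $n$ with $Z_n>2Z_{n_i}$. Let $\Gamma_i$ be the maximum of $\gamma_n$ over $n_i\leq n<n_{i+1}$. By (\ref{ltwo}) with $N=n_{i+1}-1$, the sum of $c_n^2$ over this range is at most $C$. Hence
$$
\sum_{n_i\leq n<n_{i+1}}A_n^2\leq C(\Gamma_iZ_{n_i})^2 .
$$
The left side is at least $c$, by (\ref{Zrec}) and because $Z_n$ doubles. So $\Gamma_iZ_{n_i}\geq c$. Applying (\ref{Zrec}) at $n=n_{i+1}-1$ we get, for a suitable $B$,
$$
Z_{n_{i+1}}\leq3Z_{n_i}\big(1+C(\Gamma_iZ_{n_i})^2\big)^{(r-2)/2}\leq Z_{n_i}(B\Gamma_iZ_{n_i})^{r-2}.
$$
On the other hand, (\ref{rec}) gives $\zeta_{n_{i+1}}\geq\zeta_{n_i}(\Gamma_i\zeta_{n_i})^{r-2}$. By induction $\zeta_{n_i}\geq BZ_{n_i}\to\infty$, a contradiction. The last assertion follows from (\ref{ltwo}).
\end{proof}

For higher smoothness we estimate finite differences. Write $\Delta_tH=H(\cdot+t)-H$.

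\begin{prop}\label{diff}
Let $s>1$. Suppose that $\gamma_n(s)$ is bounded and that $H$ is a $C^1$ diffeomorphism. There are an integer $N\geq2$ and a choice of $L$ such that, for every positive integer multiple $t\leq\delta_{n-1}$ of $\delta_n$,
$$
\|\Delta_t^NH\|_0\leq C\,t^s\,(tq_n)\,\big(c_n\gamma_n(s)+q_n^{-1}\big).
$$
\end{prop}
\begin{proof}
Boundedness of $\gamma_n(s)$ implies $s\leq r-1\leq k$. Put $\sigma=\min\{s-1,\nu/(2r)\}$. Choose $N\geq k+1$ with $(N-1)\sigma/K\geq s$, and take $L=N+K+1$. We have $m_n\asymp\delta_n$ and $Z_n\asymp1$. Hence
$$
A_n\leq Cc_n\gamma_n(s)q_n^{1-s}\leq Cq_n^{-\sigma},\qquad \eta_n\leq Cq_{n-1}^{-\nu/2}\leq Cq_n^{-\sigma}.
$$

Fix $x$ and put $\rho_0=\rho(0)\asymp q_n\delta_n$. Add to the polynomial $P$ of Proposition \ref{poly} the Taylor polynomial of degree $k-1$ of $\rho-P$ at $0$, and divide by $\rho_0$. We obtain a polynomial $Q$ of degree at most $K$ with
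$$
|\rho(z)-\rho_0Q(z)|\leq C\rho_0A_n|z|^k\qquad(-L\le z\leq L).
$$
The coefficients of $Q-1$ are $O(q_n^{-\sigma})$. So $|Q|\leq C$ on the complex disc of radius $R=q_n^{\sigma/K}$ about $0$.

Let $t=a\delta_n$ and $\theta=tq_n\leq1$, so that $a\rho_0\asymp\theta$. For $0\leq j\leq Na$ put $z_j=(g_n^j(x)-x)/m_{n-1}(x)$. The points $g_n^j(x)$ lie between $g_{n-1}^{\pm N}(x)$, so $|z_j|\leq L$ by (\ref{slow}). We have $z_{j+1}=z_j\pm\rho(z_j)$. With the same sign, let $T(z)=z\pm\rho_0Q(z)$ and $\tilde z_j=T^j(0)$. Both $z_j$ and $\tilde z_j$ are $O(\theta)$, and
$$
|z_{j+1}-\tilde z_{j+1}|\leq(1+C\rho_0)|z_j-\tilde z_j|+C\rho_0A_n\theta^k .
$$
Hence $|z_j-\tilde z_j|\leq CA_n\theta^{k+1}$.

Suppose that $\psi$ is holomorphic and bounded by $B$ on the disc $|z|\le R'$, where $R/2<R'\leq R$. By Cauchy's estimate, $|\psi\circ T-\psi|\leq CB\rho_0/R$ on the disc $|z|\le R'-R/(2N)$. Apply this $N$ times, starting from $\psi(z)=z$. It shows that the $N$-th differences of the sequence $\tilde z_j$ are $O(R(\rho_0/R)^N)$. An $N$-th difference with step $a$ is a sum of $a^N$ of these. It is therefore $O(\theta^NR^{1-N})=O(\theta^{k+1}q_n^{-s})$.

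Finally, $g_n^{la}(x)=H(H^{-1}(x)\pm lt)$, and $m_{n-1}(x)\asymp1/q_n$. Since $x$ was arbitrary,
$$
\|\Delta_t^NH\|_0\leq Cq_n^{-1}\theta^{k+1}(A_n+q_n^{-s})\leq Ct^s\theta^{k+1-s}\big(c_n\gamma_n(s)+q_n^{-1}\big),
$$
and $k+1-s\geq1$.
\end{proof}

\section{A construction by successive conjugations}

In this section constants depend only on $r$ and on the order of the derivatives involved.

\medskip
\textbf{The model.} Fix a $C^\infty$ function $\chi\geq0$ with support in $(0,1)$ and maximum $1$. For $a\geq0$ put
$$
V_a(z)=1+a\chi(z)-b\chi(-z),
$$
where $b\in[0,1)$ is determined by $\int(1/V_a-1)\,dz=0$. Such a $b$ exists because the integral increases with $b$, from a nonpositive value to $+\infty$. Moreover $b\leq a$, since
$$
b\int\chi\leq\int\frac{b\chi}{1-b\chi}=\int\frac{a\chi}{1+a\chi}\leq a\int\chi .
$$
Let $\Psi_a$ be the diffeomorphism of $\mathbb R$ which solves $D\Psi_a=V_a\circ\Psi_a$ and equals the identity outside $[-1,1]$. Then $\max D\Psi_a=1+a$ and $\|\Psi_a-\id\|_1\leq Ca$. Differentiating the equation, we get
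\begin{equation}\label{Psi}
|D^{j+1}\Psi_a|\leq Ca(1+a)^{j},\qquad |D^j\log D\Psi_a|\leq Ca(1+a)^{j-1}\qquad(j\geq1).
\end{equation}

\textbf{The inductive step.} Fix $n_0\ge2$ with $q_{n_0}\geq20$. Let $a_n\geq0$, $n\geq n_0$, be amplitudes such that
\begin{equation}\label{small}
\sum_{n\geq n_0}\varepsilon_n\leq\varepsilon_*,\qquad\text{where }\ \varepsilon_n=a_nq_n/q_{n+1}
\end{equation}
and $\varepsilon_*=\varepsilon_*(r)$ is a small constant. Put $l_n=\delta_{n-1}/10$. We define $C^\infty$ diffeomorphisms
$$
H_{n_0}=\id,\qquad H_{n+1}=H_n\circ\Phi_n,\qquad f_n=H_n\circ R_\alpha\circ H_n^{-1}.
$$
If $a_n=0$, let $\Phi_n=\id$. Otherwise choose a point $y_0$ and weights $\theta_i\geq0$, $0\leq i<q_n$, with
\begin{equation}\label{weights}
\sum_i\theta_i=1,\qquad \theta_i\delta_n\leq l_n .
\end{equation}
These choices may depend on $H_n$. Put
$$
y_i=y_0+i\alpha-(\theta_0+\dots+\theta_{i-1})(q_n\alpha-p_n).
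$$
This is a pseudo-orbit of $R_\alpha$ with period $q_n$, and the weights decide where it jumps. By Lemma \ref{gaps}, the gaps between the points $y_i$ have lengths in $[10l_n,20l_n]$. Define $\Phi_n(y_i+l_nz)=y_i+l_n\Psi_{a_n}(z)$ for $|z|\leq1$, and $\Phi_n=\id$ elsewhere. Set
$$
v_n=f_{n+1}-f_n,\qquad d_n=\frac{DH_n\circ H_n^{-1}}{q_n},\qquad N_n=\max_{1\leq j\leq k+2}q_n^{-j}\|D^j\log DH_n\|_0 .
$$

\begin{lemm}\label{step}
{\rm(a)} $\sum N_n\leq1/2$. Moreover $|Dd_n|\leq1/2$, $d_{n+1}\leq2d_n$ and $d_{n+2}\leq\frac34d_n$.

{\rm(b)} The function $v_n$ vanishes outside the arcs $H_n([y_i-2l_n,y_i+2l_n])$. On the $i$-th arc,
$$
|D^jv_n|\leq C\varepsilon_n\theta_i\,d_n^{\,1-j}\qquad(0\leq j\leq k+2).
$$
Also $|Df_n-1|\leq1/2$ for all $n$.

{\rm(c)} Suppose that $|D^jv_n|\leq e_nd_n^{\,r-j}$ for $0\leq j\leq k+1$ and all $n$. Then $\|\sum v_n\|_r\leq C\sum e_n$. If $r\notin\Z$, then $\|\sum v_n\|_r\leq C\sup e_n$.
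\end{lemm}
\begin{proof}
(a) We have $\log DH_{n+1}=(\log DH_n)\circ\Phi_n+\log D\Phi_n$. By (\ref{Psi}), for $j\geq1$,
$$
\frac{q_n}{q_{n+1}}D\Phi_n\leq\frac{q_n}{q_{n+1}}+\varepsilon_n,\qquad
\frac{q_n|D^{j+1}\Phi_n|}{q_{n+1}^{j+1}}\leq C\varepsilon_n,\qquad
\frac{|D^j\log D\Phi_n|}{q_{n+1}^j}\leq C\varepsilon_n .
$$
So the chain rule gives $N_{n+1}\leq(q_n/q_{n+1})N_n+C\varepsilon_n$ as long as $N_n\leq1$. By induction $N_n\leq C\sum_{m<n}\varepsilon_mq_{m+1}/q_n$, and $\sum N_n\leq C\varepsilon_*\leq1/2$. The other assertions follow from $|Dd_n|\leq N_n$ and $d_{n+1}\leq(q_n/q_{n+1}+\varepsilon_n)d_n$.

(b) Put $S=R_\alpha^{-1}\Phi_nR_\alpha\Phi_n^{-1}$, so that
$$
v_n\circ H_n=H_n\circ R_\alpha\circ S-H_n\circ R_\alpha .
$$
We have $y_i+\alpha=y_{i+1}+l_n\tau_i$ with $|\tau_i|=\theta_i\delta_n/l_n\leq1$. Hence $S$ is the identity at distance more than $2l_n$ from all $y_i$. For $|z|\leq2$,
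$$
S(y_i+l_nz)=y_i+l_n\big(\phi^{\tau_i}(z)-\tau_i\big),
$$
where $\phi^\tau(z)=\Psi_{a_n}(\Psi_{a_n}^{-1}(z)+\tau)$ is the flow of $V_{a_n}$. Now $\|V_{a_n}-1\|_{k+2}\leq Ca_n$ and $a_n|\tau_i|\leq20\varepsilon_n\theta_i\leq1$. Gronwall's inequality gives $\|\phi^{\tau_i}-\tau_i-\id\|_{k+2}\leq C\varepsilon_n\theta_i$.

Put $G(z)=(H_n(y_i+l_nz)-H_n(y_i))/d$ with $d=l_nDH_n(y_i)$. Define $\tilde G$ in the same way at the point $y_i+\alpha$. By (a), on $[-2,2]$ both maps are bounded in $C^{k+3}$ and have derivative bounded below. Also $d\asymp d_n$ on the $i$-th arc. On this arc, in the coordinate $w=(x-H_n(y_i))/d$,
$$
v_n=d\cdot Df_n(H_n(y_i))\cdot\big(\tilde G\circ(\phi^{\tau_i}-\tau_i)-\tilde G\big)\circ G^{-1}(w).
$$
This gives the estimate, provided that $Df_n\leq3/2$. The case $j=1$ and (\ref{small}) then show by induction that $|Df_n-1|\leq C\varepsilon_*\leq1/2$.

(c) By (a), the series converges in $C^k$ with norm at most $C\sup e_n$. For $r\in\Z$ the assertion is then clear. Let $r\notin\Z$ and $e_n\leq1$. Given points $x,y$ at distance $t$, let $n^*$ be the first $n$ with $d_n(x)<t$. For $n<n^*$ we have $d_n\geq d_n(x)/2$ between $x$ and $y$. Also $d_{n^*}(y)<2t$. Summing geometric series, we get
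$$
\sum_n|D^kv_n(x)-D^kv_n(y)|\leq Ct\sum_{n<n^*}d_n(x)^{r-k-1}+\sum_{n\geq n^*}\big(d_n(x)^{r-k}+d_n(y)^{r-k}\big)\leq Ct^{r-k}.
$$
\end{proof}

Put $Y_n=\int(DH_n)^{r-1}dx$ and $X_n=\int(DH_n)^{1/2}dx$. The next lemma is a converse to (\ref{Zrec}).

\begin{lemm}\label{growth}
There is $\kappa=\kappa(r)\in(0,1)$ such that
$$
Y_{n+1}\geq e^{-CN_n}(1+\kappa a_n^2)^{(r-2)/2}\,Y_n,\qquad
X_{n+1}\leq e^{CN_n}\big(1-\kappa\min\{a_n,1\}^2\big)X_n .
$$
\end{lemm}
\begin{proof}
Let $a=a_n>0$. For real $t$, a change of variables gives
$$
\int(DH_{n+1})^{1+t}dx=\int(DH_n)^{1+t}\,(D\Phi_n\circ\Phi_n^{-1})^t\,dx .
$$
Cut $\T$ at the midpoints of the gaps between the $y_i$. On each resulting arc, $\log DH_n$ varies by at most $2N_n$. The mean of $(D\Phi_n\circ\Phi_n^{-1})^t$ over the arc is $1+\vartheta\int(V_a^t-1)\,dz$ with $\vartheta\in[1/20,1/10]$. By the choice of $b$,
$$
\int(V_a^t-1)\,dz=\int\varphi(V_a)\,dz,\qquad \varphi(v)=v^t-1+t(1/v-1).
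$$

For $t=r-2$ the function $\varphi$ is nonnegative and increasing for $v\geq1$. It has a nondegenerate minimum at $1$ and grows like $v^t$. Considering the set where $\chi\geq1/2$, we see that the mean is at least $1+ca^2$ for $a\leq1$, and at least $1+ca^{r-2}$ for $a\geq1$. In both cases it is at least $(1+\kappa a^2)^{(r-2)/2}$, if $\kappa$ is small.

For $t=-1/2$ we have $\varphi(v)=-\frac12(v^{-1/2}-1)^2$. So the mean is at most $1-c\min\{a,1\}^2$.
\end{proof}

\section{Proofs of main Theorems}

\textbf{Sufficiency in Theorem \ref{main2}.} Let $\alpha\in\Hr$ and $f\in\Dr$. By Proposition \ref{bounded}, the martingale $U_n$ converges in $L^{r-1}(\mu)$ to a function $U$. The partitions $\xi_n$ generate the Borel sets, so $dx=U\,d\mu$. Thus $H$ is absolutely continuous and $DH=U\circ H\in L^{r-1}$. Since $DH\circ R_\alpha=(Df\circ H)\,DH$, the zero set of $DH$ is invariant under $R_\alpha$. By ergodicity it has measure zero, so $H^{-1}$ is absolutely continuous as well.

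Suppose in addition that $(\gamma_n)\in\ell^{p(r,1)}$. By (\ref{An}), $A_n\leq Cc_n\gamma_n$. The sequence $c_n$ is bounded, and it lies in $\ell^2$ if $r\in\Z$. So $\sum A_n<\infty$ in both cases. By Lemma \ref{ratio}, $\log u_n$ converges uniformly and $U=\lim u_n$. Hence $DH$ is continuous and positive. \qed

\medskip
\textbf{Sufficiency in Theorem \ref{main1}.} Let $s>1$ and $(\gamma_n(s))\in\ell^{p(r,s)}$. Then $\gamma_n\leq Cq_n^{1-s}$, and $\alpha\in\Hr$ by Lemma \ref{chains}(b). So $H$ is a $C^1$ diffeomorphism, and Proposition \ref{diff} applies. The sequence $b_n=c_n\gamma_n(s)+q_n^{-1}$ is bounded. If $s\in\Z$ it is summable, by Propositions \ref{moment} and \ref{bounded}.

Let $H-\id=\sum_j\psi_j$ be a Littlewood--Paley decomposition. Thus for $j\ge1$ the term $\psi_j$ is given by a Fourier multiplier $\phi(2^{-j}\xi)$, where $\phi$ is smooth and supported in $1/2\leq|\xi|\leq2$. For large $j$, define $n=n(j)$ by $\delta_n\leq2^{-j-2}<\delta_{n-1}$. Choose a multiple $t$ of $\delta_n$ in $[2^{-j-3},2^{-j-2}]$. On the support of $\phi(2^{-j}\xi)$ we have $1/16\leq t|\xi|\leq1/2$. Therefore the multipliers $\phi(2^{-j}\xi)(e^{2\pi it\xi}-1)^{-N}$ are dilates of a bounded family of test functions, and their kernels are bounded in $L^1$. It follows that
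$$
2^{js}\|\psi_j\|_0\leq C2^{js}\|\Delta_t^NH\|_0\leq C2^{-j}q_n\,b_n .
$$
For each $n$, the sum of $2^{-j}q_n$ over all $j$ with $n(j)=n$ is at most $8$.

If $s\notin\Z$, we have shown that $2^{js}\|\psi_j\|_0$ is bounded, which is the classical characterization of $C^s$ \cite{Zy}. If $s\in\Z$, Bernstein's inequality gives $\sum_j\|\psi_j\|_s<\infty$. In both cases $H$ is a $C^s$ diffeomorphism. \qed

\medskip
For the converse statements we use the following observation. Suppose that $f$ is a $C^r$ diffeomorphism and $f\circ H=H\circ R_\alpha$, where $H$ is continuous, nondecreasing and of degree one. If $H$ were constant on an arc, it would be constant on all its images under $R_\alpha$, which is impossible. So $H$ is a homeomorphism, and $f\in\Dr$.

\medskip
\textbf{Necessity of the condition $\Hr$.} Let $\alpha\notin\Hr$. Take a chain $\omega_n\to0$ with $\zeta_n\to\infty$, so that $\sum(\gamma_n\zeta_n)^2=\infty$. Let $\mathcal S$ be the set of $n\geq n_0$ such that $q_{n+1}\geq20q_n$ and $\zeta_{n+1}>\zeta_n$.

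If $q_{n+1}<20q_n$, then $\gamma_n\zeta_n\leq20\omega_n^{r-2}$, which is summable by Lemma \ref{chains}(a). Hence the product of the ratios $\zeta_{n+1}/\zeta_n$ over $n\notin\mathcal S$ converges, and the product over $n\in\mathcal S$ diverges. In particular $\sum_{n\in\mathcal S}(\gamma_n\zeta_n)^2=\infty$.

Fix $B$ with $(\kappa B^2)^{(r-2)/2}\geq2$. Run the construction of Section 7 with
$$
a_n=B\gamma_n\zeta_n\quad(n\in\mathcal S),\qquad a_n=0\quad(n\notin\mathcal S).
$$
Since $\varepsilon_n\leq B\omega_n^{r-2}$, condition (\ref{small}) holds when $n_0$ is large. For $n\in\mathcal S$ take $y_0=0$ and weights $\theta_i$ proportional to $DH_n(i\alpha)^{r-1}$. Condition (\ref{weights}) holds because $\delta_n\leq l_n$.

By Lemmas \ref{gaps} and \ref{step}(a), $\sum_iDH_n(i\alpha)^{r-1}\asymp q_nY_n$. Also $DH_n(i\alpha)\asymp q_nd_n$ on the $i$-th arc of Lemma \ref{step}(b). Since $\varepsilon_n=B\zeta_nq_n^{2-r}$, that lemma gives
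\begin{equation}\label{vn}
|D^jv_n|\leq C\,\frac{\zeta_n}{Y_n}\,d_n^{\,r-j}\qquad(n\in\mathcal S,\ 0\leq j\leq k+1).
\end{equation}

For $n\in\mathcal S$ we have $(1+\kappa a_n^2)^{(r-2)/2}\geq\zeta_{n+1}/\zeta_n$. By Lemma \ref{growth}, the sequence $\zeta_n/Y_n$ is therefore bounded. If $r\in\Z$ and $n\in\mathcal S$, then $\zeta_{n+1}/\zeta_n=(\gamma_n\zeta_n)^{r-2}$, so that even $(1+\kappa a_n^2)^{(r-2)/2}\geq2\zeta_{n+1}/\zeta_n$. In this case $\sum_{n\in\mathcal S}\zeta_n/Y_n<\infty$. By (\ref{vn}) and Lemma \ref{step}, in both cases $f=\lim f_n$ is a $C^r$ diffeomorphism.

Since $\|H_{n+1}-H_n\|_0\leq C\max d_n$, the maps $H_n$ converge uniformly to a map $H$ with $f\circ H=H\circ R_\alpha$. So $f\in\Dr$.

It remains to show that $H$ is singular. We argue as in Kakutani's theorem \cite{Ka1948}. Cut $\T$ into $q_n$ equal arcs $I$. Each composition $\Phi_n\circ\dots\circ\Phi_m$ moves points by at most $\sum_{j\geq n}2l_j\leq C/q_n$. So $|H(I)|\leq C|I|\min_IDH_n$ by Lemma \ref{step}(a). Therefore
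$$
\int(DH)^{1/2}dx\leq\sum_I\big(|I|\,|H(I)|\big)^{1/2}\leq CX_n .
$$
Since $\sum a_n^2=\infty$, Lemma \ref{growth} gives $X_n\to0$. Hence $DH=0$ almost everywhere. \qed

\medskip
\textbf{Necessity of the $\ell^p$ conditions.} Let $s\geq1$, and suppose that $(\gamma_n(s))\notin\ell^{p(r,s)}$. We construct $f\in\Dr$ with $H\notin C^s$, which will complete the proofs of both theorems. Constants may now depend on $s$.

\begin{lemm}\label{block}
There are $C^\infty$ diffeomorphisms $\Theta_j$ such that $\Theta_j\to\id$ uniformly, $\Theta_jR_\alpha\Theta_j^{-1}\to R_\alpha$ in $C^r$, and the following holds.

{\rm(a)} If $s\notin\Z$, then $[\Theta_j]_s\to\infty$.

{\rm(b)} If $s\in\Z$, then $\Theta_j\to\id$ in $C^{s-1}$, and $\max D^s(\Theta_j-\id)\geq c_*$ for a constant $c_*>0$.
\end{lemm}
\begin{proof}
We run the construction with $n_0$ large and amplitudes $a_n=e_n\gamma_n$, where $0\leq e_n\leq1$ and only finitely many $e_n$ are nonzero. Then $\varepsilon_n=e_nq_n^{2-r}$, so (\ref{small}) holds. The weights will satisfy $\theta_i\leq2/q_n$, which implies (\ref{weights}). As long as $DH_n\asymp1$, Lemma \ref{step}(b) gives
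\begin{equation}\label{flat}
\|D^jv_n\|_0\leq Ce_nq_n^{j-r}\qquad(0\leq j\leq k+2).
\end{equation}
Let $\Theta$ be the final value of $H_n$. Put $b_n=a_nq_n^{s-1}=e_n\gamma_n(s)$.

(a) Use a single level $n$ at which $\gamma_n(s)$ is large, with $e_n=\gamma_n(s)^{-1/2}$ and equal weights. Then $\|v_n\|_r\leq Ce_n$ and $\|\Theta-\id\|_0\leq2l_n$. The function $\Psi_a-\id$ is supported in $[-1,1]$, so $[\Psi_a]_s\geq c\|D\Psi_a-1\|_0\geq ca$. By rescaling, $[\Theta]_s\geq cb_n=c\gamma_n(s)^{1/2}$. Now let $\gamma_n(s)\to\infty$ along a subsequence.

(b) Let $\epsilon>0$ be small, and let $b_*>0$ be a small constant depending only on $r$ and $s$. By duality we can choose the $e_n$, $n\ge n_0$, so that $\sum b_n=b_*$ and
$$
\sup e_n\leq\epsilon\quad\text{if }r\notin\Z,\qquad \sum e_n^2\leq\epsilon^2\quad\text{if }r\in\Z .
$$
By (\ref{Psi}), $\|\Phi_n-\id\|_s\leq Cb_n$ and $\|\Phi_n-\id\|_{s-1}\leq Cb_n/q_n$. The chain rule then gives, for any choice of base points and weights,
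$$
\|H_n-\id\|_s\leq Cb_*\leq1/2,\qquad \|H_n-\id\|_{s-1}\leq C/q_{n_0}.
$$

\emph{Choice of the base points.} The function $D^s(\Psi_a-\id)$ has zero mean on $[-1,1]$, and its $L^1$ norm is at least $c\|\Psi_a-\id\|_1\geq ca$ if $s\geq2$. So its maximum is at least $ca$. This is also true for $s=1$. Let the maximum, for $a=a_n$, be attained at $z^*\in[-1,1]$. Choose $y_0$ so that $y_0+l_n\Psi_{a_n}(z^*)$ is a maximum point of $D^sH_n$. Evaluating $D^s(H_n\circ\Phi_n)$ at $y_0+l_nz^*$, we obtain
$$
\max D^sH_{n+1}\geq\max D^sH_n+cb_n-Cb_n/q_n .
$$
For large $n_0$ this gives $\max D^s(\Theta-\id)\geq c_*:=cb_*/2$.

\emph{Choice of the weights.} If $r\notin\Z$, take equal weights. Then $\|\sum v_n\|_r\leq C\epsilon$ by (\ref{flat}) and Lemma \ref{step}(c).

Let $r\in\Z$, and suppose that the weights have been chosen at all levels below $n$. By (\ref{flat}), $\|D^{r+1}f_n\|_0\leq C\epsilon q_n$. For $m\leq m'<n$, integration by parts gives
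$$
\Big|\int D^rv_m\,D^rv_{m'}\,dx\Big|\leq Ce_me_{m'}\,q_m/q_{m'} .
$$
Hence $\|D^rf_n\|_{L^2}\leq C\epsilon$. Let $B_i$ be the image under $H_n$ of the $2\delta_{n-1}$-neighbourhood of $y_0+i\alpha$, for $0\leq i<q_n$. These arcs have length $\asymp1/q_n$ and bounded overlap.

Call $i$ \emph{bad} if $\sup_{B_i}|D^rf_n|>\sqrt\epsilon$. In that case $|D^rf_n|\geq\sqrt\epsilon-C\epsilon\geq\sqrt\epsilon/2$ on all of $B_i$. The $L^2$ bound shows that there are at most $C\epsilon q_n\leq q_n/2$ bad indices. Give them weight zero, and give the other indices equal weights.

By Lemma \ref{step}(b), $v_n$ is then supported in arcs $B_i$ on which $|D^rf_n|\leq\sqrt\epsilon$. By induction $\|D^rf_n\|_0\leq\sqrt\epsilon+C\epsilon$ for all $n$. The lower derivatives of $\sum v_n$ are $O(\epsilon)$ by (\ref{flat}).

In both cases, it remains to let $\epsilon\to0$ and $n_0\to\infty$.
\end{proof}

Put $G_0=\id$ and $G_{i+1}=G_i\circ R_t\Theta_jR_{-t}$, where $j$ and $t$ depend on $i$. The map $G_i$ is smooth and rotations commute. So by taking $j$ large we can make
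$$
\|G_{i+1}-G_i\|_0\qquad\text{and}\qquad \|G_{i+1}R_\alpha G_{i+1}^{-1}-G_iR_\alpha G_i^{-1}\|_r
$$
as small as we wish, uniformly in $t$. We can also arrange that $[G_i]_s\to\infty$, as follows.

If $s\notin\Z$, take $t=0$. Composition on the left with $G_i^{-1}$ preserves bounded sets in $C^s$, so $[G_i\circ\Theta_j]_s\to\infty$ as $j\to\infty$.

If $s\in\Z$, choose $t$ so that $R_t\Theta_jR_{-t}$ sends a maximum point of its own $s$-th derivative to a maximum point of $D^sG_i$. For $s=1$ this gives $\max DG_{i+1}\geq(1+c_*)\max DG_i$. For $s\geq2$ we use that $\Theta_j\to\id$ in $C^{s-1}$. For large $j$ the inequality $DG_i>1/2$ persists, and the chain rule gives $\max D^sG_{i+1}\geq\max D^sG_i+c_*/4$.

The seminorm $[\,\cdot\,]_s$ is lower semicontinuous under uniform convergence. So $G_i$ has a closed $C^0$-neighbourhood in which every $C^s$ map has seminorm at least $[G_i]_s/2$. Choose the later steps so small that $H=\lim G_i$ lies in each of these neighbourhoods, and that $G_iR_\alpha G_i^{-1}$ converges in $C^r$ to a map $f$ with $\|f-R_\alpha\|_r\leq1/2$. Then $f\in\Dr$, and its conjugacy $H$ is not of class $C^s$. Theorems \ref{main1} and \ref{main2} are proved. \qed

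\medskip
\textbf{Afterthought.} The conditions in Theorem \ref{main1} involve only the sizes of the small divisors, as for the linear cohomological equation. The condition $\Hr$ has a different origin. It comes from the factor $Z_n$ in (\ref{An}), which would be identically $1$ for $r=2$. This resembles the difference between the Brjuno condition and the condition $\mathcal H$ in the analytic theory \cite{Yo2002}. We have not considered Sobolev classes $W^{r,p}$, which are the natural extension of the setting of \cite{BCD,KO2}. There the arithmetic condition may depend on $p$, because other moments of $U_n$ would enter Proposition \ref{moment}.

\end{document}
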